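\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\epsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}

\title{Varadhan's formula for generic degenerate diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Varadhan formula under the weak H\"ormander condition. For an open dense set of diffusions driven by one Brownian motion on a compact manifold, and for a diffusion along any foliation with a generic drift, the heat kernel satisfies $\log p_t=-(1+O(\sqrt t))E_t$ uniformly away from the diagonal. Here $E_t$ is the cost of the control problem with drift, and it may be arbitrarily large. Its order of magnitude depends on the long time dynamics of the noise. If the noise acts along an ergodic volume preserving flow of entropy $h$ on a compact three-manifold, then $t\log p_t(x,y)/\log^2t\to-2/h^2$ for almost all $x,y$.
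\end{abstract}

\section{Introduction}

By the theorems of Varadhan \cite{Var} and L\'eandre \cite{Le}, the heat kernel of an elliptic diffusion, or of one satisfying the strong H\"ormander condition, has logarithm $-(1+o(1))\,\mathrm{dist}^2(x,y)/2t$ in short time. The distance is the one defined by the noise, and the drift plays no role. Under the weak H\"ormander condition the kernel is still smooth, but this distance can be infinite for almost all pairs of points. The purpose of this paper is to find what replaces the formula in the generic case.

Let $X_0,\dots,X_m$ be smooth vector fields on a connected Riemannian manifold $M$ without boundary, of dimension $n$, with distance $d$ and volume $\mu$. We study the Stratonovich equation
\begin{equation}\label{sde}
dx_t=\sum_{i=1}^mX_i(x_t)\circ dw^i_t+X_0(x_t)\,dt .
\end{equation}
Throughout, \emph{either $M$ is compact, or a group of isometries preserving every $X_i$ acts cocompactly on $M$}. Left invariant fields on a Lie group are of the second kind. The weak H\"ormander condition asks that the ideal generated by $X_1,\dots,X_m$ in the Lie algebra of $X_0,\dots,X_m$ span every tangent space. It gives a smooth transition density $p_t(x,y)$ with respect to $\mu$.

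A \emph{trajectory} is a solution of $\dot\gamma=X_0(\gamma)+\sum_i u^iX_i(\gamma)$ with $u\in L^2$, and its \emph{energy} is $\frac12\int|u|^2$. Set
\[
E_t(x,y)=\inf\Big\{\frac12\int_0^t|u_s|^2ds:\ \gamma_0=x,\ \gamma_t=y\Big\}\in[0,\infty],
\]
and define $E_t(x,B)$ and $E_t(B,B')$ for sets by taking infima.

Ben Arous and Wang \cite{BW} call an event \emph{very rare} when the classical large deviation principle assigns it an infinite rate. For nilpotent systems they found a finite list of faster rates, all rational powers of $1/t$, and in a solvable example they found the rate $t^{-1}\log^2t$. They also asked for which events the log-probability is equivalent to minus the least energy. For the endpoint and its density, the question is whether
\begin{equation}\label{guess}
\log\p_x(x_t\in B)\sim-E_t(x,B),\qquad \log p_t(x,y)\sim-E_t(x,y)\qquad(t\to0).
\end{equation}
They verified the first relation for half-planes in two examples, and gave a set of paths for which its analogue fails. Pagliarani and Polidoro \cite{PP} proposed the second relation as the right form of Varadhan's formula. They obtained it for one diffusion, Yor's process, conditionally on inequalities that they checked numerically.

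The other results that we know of concern special structures as well. The formula is explicit for linear equations, and Ren, Yang and Zhang \cite{RYZ} proved it for Kolmogorov's diffusion perturbed by a singular force. Kolokoltsov \cite{Kol} obtained expansions for a class of equations with a prescribed polynomial structure. Franchi \cite{Fra} and Perruchaud \cite{Per} studied planar kinetic Brownian motion at rescaled endpoints. Two-sided bounds with different constants in the two exponents are proved in \cite{DM,CPR}.

The difficulty is that \eqref{guess} is not local. If $y$ cannot be reached from $x$ along the noise, the controls which join them in time $t$ have $\int|u|\to\infty$ as $t\to0$. There is no limiting path to expand around, and in general there is no scaling.

\begin{example}\label{ex-geo}
Let $M$ be the unit tangent bundle of a closed oriented surface of negative curvature. Let $X_1$ generate the geodesic flow and let $X_0$ rotate the fibres. The fields $X_1$, $[X_1,X_0]$, $[X_1,[X_1,X_0]]$ form a frame, since the last one is, up to sign, the curvature times $X_0$. In time $t$ the drift turns the direction by the angle $t$ only. To leave the initial geodesic, the particle has to travel until the instability of the flow has magnified this angle.
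\end{example}

We will work with the following class of systems.

\begin{definition}\label{def-kin}
The system \eqref{sde} is \emph{kinetic} if one of two conditions holds.
\begin{itemize}
\item[(S)] There is a single noise, $m=1$, and the fields $X_1$ and $(\ad X_1)^jX_0$, $j\ge1$, span every tangent space. The field $X_1$ may have zeros.
\item[(F)] The fields $X_1,\dots,X_m$ span the tangent bundle of a foliation of dimension $k\ge1$, and the weak H\"ormander condition holds. Moreover, let $(v,z)\in\R^k\times\R^q$ be foliation coordinates, with plaques $\{z=\mathrm{const}\}$, and let $b(v,z)$ be the $z$-component of $X_0$. Then for every $z$ and every $\lambda\in\R^q\setminus\{0\}$, the critical points of $v\mapsto\lambda\cdot b(v,z)$ are isolated.
\end{itemize}
\end{definition}

Here is the main result.

\begin{theorem}\label{main}
Let the system be kinetic and let $\delta>0$. There are $C,t_0>0$ such that, for all $t\le t_0$ and all $x,y$ with $d(x,y)\ge\delta$,
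\[
\exp\big(-(1+C\sqrt t)E_t(x,y)\big)\ \le\ p_t(x,y)\ \le\ \exp\big(-(1-C\sqrt t)E_t(x,y)\big).
\]
In particular $p_t(x,y)=0$ if and only if $E_t(x,y)=\infty$.
\end{theorem}

No bound on $E_t$ is assumed, so the estimate covers all rates at once. It answers the question of \cite{BW} for every endpoint set which is not too thin, for instance a bounded Lipschitz domain.

\begin{corollary}\label{sets}
Let the system be kinetic and let $B$ be a Borel set with $d(x,B)>0$. Suppose that for some $N,r_*>0$ we have $\mu(B\cap B(y,r))\ge r^N$ for all $y\in B$ and $r\le r_*$. Then
\[
\log\p_x(x_t\in B)=-(1+O(\sqrt t))\,E_t(x,B).
\]
\end{corollary}

When $m\ge2$, generic fields $X_1,\dots,X_m$ satisfy the strong H\"ormander condition \cite{Lob}, and we are in the classical situation. So the problem arises when there is one noise, or when the noise is constrained, for instance to lie along a foliation. In these two cases our hypothesis is the typical one.

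\begin{theorem}\label{generic}
Let $M$ be compact, and use the $C^\infty$ topology.
\begin{itemize}
\item[(1)] Condition {\rm(S)} holds for an open dense set of pairs $(X_0,X_1)$.
\item[(2)] For any $X_1,\dots,X_m$ spanning the tangent bundle of a foliation of positive dimension, {\rm(F)} holds for all $X_0$ in an open dense set. If $m=1$, these $X_0$ also satisfy {\rm(S)}.
\end{itemize}
\end{theorem}

It remains to find the size of $E_t$. This is now a question of dynamics, and for conservative flows in dimension three it has a simple answer. We use the convention $2/0=\infty$.

\begin{theorem}\label{entropy}
Let $M$ be compact with $n\ge3$, and assume {\rm(S)}. Suppose that the flow of $X_1$ preserves $\mu$ and is ergodic. Let $\chi_*$ and $\chi^*$ be the least and the greatest absolute value of its $n-1$ Lyapunov exponents transverse to the flow. For almost every $(x,y)$, all limit points of $t\log p_t(x,y)/\log^2t$ as $t\to0$ lie between $-2/\chi_*^2$ and $-2/(\chi^*)^2$. If $n=3$ and $h$ is the Kolmogorov--Sinai entropy of the flow for the normalized volume, then for almost every $(x,y)$,
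\begin{equation}\label{eq-entropy}
\lim_{t\to0}\frac{t}{\log^2t}\,\log p_t(x,y)=-\frac2{h^2}.
\end{equation}
\end{theorem}

The limit depends neither on the points nor on the drift. In Example \ref{ex-geo}, the heat kernel in short time thus determines the Liouville entropy of the surface. When the entropy vanishes, other rates appear.

\begin{example}
Let $X_1$ generate an irrational linear flow on the two-torus. We will see in Section \ref{sec-torus} that the exponent $\log|\log p_t|/\log(1/t)$ has lower limit $3$, while its upper limit can be any number in $[3,\infty]$, according to the arithmetic of the slope.
\end{example}

Some hypothesis beyond H\"ormander's is needed in Theorem \ref{main}, as Section \ref{sec-bad} shows. We do not treat leaves on which the noise is only bracket generating, nor general nilpotent systems.

The proof of Theorem \ref{main} rests on a comparison of two scales. Consider a piece of trajectory of duration $\tau$ and energy $\omega$ which moves a fixed small distance along the noise. Its ends can be moved by $r/\omega$ in any direction, at a relative cost $O(r)$ in energy. On the other hand, a restoring force of strength $\omega$ brings the transverse fluctuations of the diffusion down to $\sqrt\tau/\omega$, at a relative cost $O(\sqrt\tau)$. So the fluctuations can be corrected within each piece, however large $\omega$ is, and they do not accumulate along a long trajectory. Section \ref{sec-model} proves these two facts for a local model. Section \ref{sec-general} deduces Theorem \ref{main} and Corollary \ref{sets}, and proves Theorem \ref{generic}. Section \ref{sec-ex} contains the proof of Theorem \ref{entropy} and the examples.

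\section{Local estimates for a model kinetic diffusion}\label{sec-model}

Write $y=(v,z)\in\R^k\times\R^q$, and let $Q_r$ be the open ball of radius $r$ about the origin. The model and its control system are
\begin{equation}\label{model}
\begin{cases}dv=\sigma(y)\circ dw+\beta(y)\,ds,\\ dz=b(y)\,ds,\end{cases}
\qquad\qquad
\begin{cases}\dot v=\sigma(y)u+\beta(y),\\ \dot z=b(y).\end{cases}
\end{equation}
The coefficients are bounded with all their derivatives, and $\sigma\sigma^T$ is uniformly positive definite. We write $\sigma^+=\sigma^T(\sigma\sigma^T)^{-1}$, and $\hat\beta$ for the drift of $v$ in It\^o form. We assume that in $Q_3$ the critical points of $v\mapsto\lambda\cdot b(v,z)$ are isolated for all $z$ and all $\lambda\ne0$. Fix $\rho>0$.

\begin{definition}
A \emph{sweep} is a trajectory $\bar y=(\bar v,\bar z):[0,\tau]\to Q_2$ of \eqref{model} such that $\bar v([0,\tau])$ has diameter at least $\rho$. Its energy is denoted by $\omega$.
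\end{definition}

In this section $\tau\le\tau_0$ is small. The constants $\tau_0,c,C,\dots$ depend only on the model and on $\rho$, never on the sweep. The norm $\|\cdot\|_2$ is that of $L^2[0,\tau]$. Since $\rho\le C(\sqrt{\tau\omega}+\tau)$, every sweep satisfies
\begin{equation}\label{basic}
\tau\omega\ge c,\qquad \omega\ge1,\qquad \|\dot{\bar v}\|_2^2\le C\omega .
\end{equation}
The vector $\sigma^+(\bar y)(\dot{\bar v}-\beta(\bar y))$ is an orthogonal projection of the control, and $\sigma^+$ is bounded and Lipschitz. Hence for any path $y$ with $\sup|y-\bar y|\le r$ and any $f\in L^2$,
\begin{equation}\label{energy}
\|\sigma^+(y)f\|_2\le(1+Cr)\sqrt{2\omega}+C\|f-\dot{\bar v}+\beta(\bar y)\|_2 .
\end{equation}

We measure displacements of the endpoint after the dilation $S(v,z)=(v,\omega z)$. Given a Lipschitz path $K$ of $k\times(k+q)$ matrices with $K_0=0$, define $\bar y^\theta=(\bar v^\theta,\bar z^\theta)$ and $F$, for $\theta\in\R^{k+q}$, by
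\[
\bar v^\theta=\bar v+K\theta,\qquad \dot{\bar z}^\theta=b(\bar y^\theta),\quad \bar z^\theta_0=\bar z_0,\qquad F(\theta)=S(\bar y^\theta_\tau-\bar y_\tau).
\]

\begin{lemma}\label{deform}
One can choose $K$ so that $|K|\le C$, $\|\dot K\|_2^2\le C\omega$, $\|DF\|\le C$, and the following holds for some constants $r_1,C_1$. If $r\le r_1$ and $G$ is continuous on $\{|\theta|\le C_1r\}$ with $|G-F|\le r$, then the image of $G$ contains the closed ball of radius $r$ about $0$.
\end{lemma}

\begin{proof}
There is $c_1>0$ such that
\[
\max_{v\in\Gamma}|\lambda^T\partial_vb(v,z)|\ge c_1
\]
for every unit $\lambda$, every $|z|\le2$ and every compact connected $\Gamma\subset\{|v|\le2\}$ of diameter at least $\rho$. Otherwise, passing to a limit in $\lambda$, in $z$ and in the Hausdorff metric, we would find a connected set of critical points of diameter at least $\rho$.

Apply this to $\Gamma=\bar v([0,\tau])$. We can choose successively times $s_1,\dots,s_q$ and unit vectors $\nu_1,\dots,\nu_q\in\R^k$ such that each $g_j=\partial_vb(\bar v_{s_j},\bar z_0)\nu_j$ is at distance at least $c_1$ from the span of the preceding ones. The matrix $(g_1,\dots,g_q)$ then has a bounded inverse.

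Let $\ell=\kappa/\omega$, where $\kappa$ is a small constant. By \eqref{basic} we may assume $\ell\le\tau$. Let $I_j\subset[0,\tau]$ be an interval of length $\ell$ containing $s_j$, and let $f_j$ be the symmetric tent function of height $2$ over $I_j$. Let $f_0(s)=(1-(\tau-s)/\ell)_+$. For $\theta=(\theta',\theta'')\in\R^k\times\R^q$ put
\[
K_s\theta=f_0(s)\theta'+\sum_{j=1}^qf_j(s)\,\theta''_j\,\nu_j .
\]
Then $|K|\le C$, $\int|K|\le C\ell$ and $\|\dot K\|_2^2\le C/\ell$. Let $R^\theta(s,s')=I+O(\tau)$ be the resolvent of $\partial_zb(\bar y^\theta)$. We have
\[
\partial_\theta\bar z^\theta_s=\int_0^sR^\theta(s,s')\,\partial_vb(\bar y^\theta_{s'})K_{s'}\,ds'=O(\ell).
\]
The second derivatives solve the same linear equation with a source $O((|K|+\ell)^2)$, so they too are $O(\ell)$. Hence $DF$ and $D^2F$ are bounded.

On $I_j$ we have $|\bar v-\bar v_{s_j}|\le C\sqrt{\ell\omega}=C\sqrt\kappa$. Therefore
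\[
\omega\,\partial_{\theta''_j}\bar z^\theta_\tau\big|_{\theta=0}=\kappa\big(g_j+O(\sqrt\kappa+\tau)\big).
\]
The first component of $F$ is $\theta'$. So once $\kappa$ and $\tau_0$ are fixed small enough, $DF(0)$ is block triangular with a bounded inverse.

Finally, let $|\zeta|\le r$. On $\{|\theta|\le C_1r\}$ the map $\theta\mapsto\theta-DF(0)^{-1}(G(\theta)-\zeta)$ is bounded by $C(r+C_1^2r^2)$. For $C_1$ large and $r_1$ small it sends this ball into itself. Brouwer's theorem gives a solution of $G(\theta)=\zeta$.
\end{proof}

We keep this choice of $K$. The first consequence is deterministic.

\begin{lemma}\label{move}
Let $r$ be less than a small constant, and let $|y'-\bar y_0|\le r/\omega$ and $|y''-\bar y_\tau|\le r/\omega$. There is a trajectory in $Q_3$ from $y'$ to $y''$, of duration $\tau$ and energy at most $(1+Cr)\omega$.
\end{lemma}

\begin{proof}
Write $y'=(v',z')$. Put $v^\theta=\bar v^\theta+v'-\bar v_0$ and solve $\dot z^\theta=b(v^\theta,z^\theta)$ with $z^\theta_0=z'$. By Gronwall's lemma $|y^\theta-\bar y^\theta|\le Cr/\omega$. So $G(\theta)=S(y^\theta_\tau-\bar y_\tau)$ is within $Cr$ of $F$. Lemma \ref{deform} gives $|\theta|\le Cr$ with $y^\theta_\tau=y''$. This path stays within $Cr$ of $\bar y$. It is the trajectory with control $\sigma^+(y^\theta)(\dot v^\theta-\beta(y^\theta))$, and \eqref{energy} bounds its energy.
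\end{proof}

The second consequence is a lower bound for the density with the exact constant. Bounding a density from below through Girsanov's theorem and a finite dimensional family of shifts is classical \cite{Bis,Le,BL}. Here we add a restoring force of strength $\omega$, which makes the estimate uniform in the energy.

\begin{proposition}\label{local}
Let $|y'-\bar y_0|\le\omega^{-2}$, and let $B$ be a Borel subset of the ball of radius $\omega^{-2}$ about $\bar y_\tau$, with Lebesgue measure $|B|$. The diffusion \eqref{model} satisfies
\[
\p_{y'}\big(y_\tau\in B,\ y([0,\tau])\subset Q_3\big)\ge e^{-(1+C\sqrt\tau)\omega}\,|B| .
\]
\end{proposition}

\begin{proof}
(1) \emph{Change of measure.} For $|\theta|\le1$ define $y^\theta=(\bar v^\theta+\xi^\theta,z^\theta)$ by the It\^o equation
\begin{equation}\label{ou}
d\xi^\theta=-\omega\,\xi^\theta ds+\sigma(y^\theta)\,dw,\qquad dz^\theta=b(y^\theta)\,ds,\qquad y^\theta_0=y'.
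\end{equation}
This is \eqref{model} with $dw$ replaced by $dw+U^\theta ds$, where
\[
U^\theta=\sigma^+(y^\theta)\big(\dot{\bar v}+\dot K\theta-\omega\xi^\theta-\hat\beta(y^\theta)\big).
\]
Let $Z^\theta=\exp(-\int_0^\tau U^\theta\cdot dw-\frac12\|U^\theta\|_2^2)$. Apply Girsanov's theorem with $U^\theta$ stopped when $\int|U^\theta|^2$ reaches a level, and let the level go to infinity. For every Borel set $\mathcal A$ of paths and every $\theta$ we get
\begin{equation}\label{girs}
\p_{y'}(y\in\mathcal A)\ge\E\big[Z^\theta\,\mathbf 1_{\mathcal A}(y^\theta)\big].
\end{equation}

(2) \emph{Size of the fluctuations.} We take versions of all these random variables which are smooth in $\theta$ \cite{Kun}, and often omit $\theta$. Write $H=\cO(a)$ if, for every $p<\infty$, the variable $H$ and its $\theta$-derivatives of order at most two have $L^p(\p)$ norm at most $C_pa$, uniformly in $|\theta|\le1$. Such bounds multiply. If $H_s=\cO(a_s)$, then $\int H\,ds=\cO(\int a)$, and for adapted $H$ the Burkholder inequality gives $\int H\,dw=\cO(\|a\|_2)$. By the Sobolev embedding in $\theta$, $H=\cO(a)$ implies $\E\|H\|_{C^1}\le Ca$.

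We have
\begin{equation}\label{mild}
\xi_s=e^{-\omega s}\xi_0+\int_0^se^{-\omega(s-s')}\sigma(y^\theta_{s'})\,dw_{s'} .
\end{equation}
The kernel is at most $1$ and $K$ is bounded. Differentiating in $\theta$ and using Gronwall's lemma, we get $y_s^\theta=\cO(1)$, with constants independent of $\omega$. Inserting this in \eqref{mild} gives
\begin{equation}\label{xi}
\xi_s=\cO(\omega^{-1/2}).
\end{equation}

Let $\zeta=z^\theta-\bar z^\theta$. Then $|\zeta_0|\le\omega^{-2}$ and $\dot\zeta=A_1\xi+A_2\zeta$, where the matrices $A_1,A_2$ are bounded and $\cO(1)$. Hence $\zeta_s=\cO(\omega^{-1/2})$. Taylor's formula now gives
\[
\dot\zeta=\partial_vb(\bar y^\theta)\xi+\partial_zb(\bar y^\theta)\zeta+\cO(\omega^{-1}).
\]
With the deterministic matrix $N_s=R^\theta(\tau,s)\partial_vb(\bar y^\theta_s)$, it follows that
\[
\omega\zeta_\tau=\int_0^\tau N_s\,\omega\xi_s\,ds+\cO(\tau+\omega^{-1}).
\]
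Put $a_s=1+|\dot{\bar v}_s|+|\dot K_s|$, so that $\|a\|_2^2\le C\omega$. Then $N_s=\cO(1)$ and $\dot N_s=\cO(a_s)$. By \eqref{ou} and an integration by parts,
\[
\int_0^\tau N\,\omega\xi\,ds=\int_0^\tau N\sigma(y^\theta)\,dw-\big[N\xi\big]_0^\tau+\int_0^\tau\dot N\xi\,ds
=\cO\big(\sqrt\tau+\omega^{-1/2}+\omega^{-1/2}\sqrt{\tau\omega}\big).
\]
Since $\omega^{-1}\le C\tau$, the map $G(\theta)=S(y^\theta_\tau-\bar y_\tau)$ satisfies
\[
G-F=(\xi_\tau,\omega\zeta_\tau)=\cO(\sqrt\tau).
\]

By \eqref{xi} we also have $\|\omega\xi\|_2^2=\cO(\tau\omega)$ and $U_s=\cO(a_s+\sqrt\omega)$, so that $\int_0^\tau U\cdot dw=\cO(\sqrt\omega)$. Lastly, an integration by parts in \eqref{mild} gives
\[
\sup_s|\xi_s|\le|\xi_0|+2\sup_s\Big|\int_0^s\sigma(y^\theta)\,dw\Big| .
\]
The Sobolev and Burkholder inequalities then yield $\E\sup_{\theta,s}|\xi^\theta_s|\le C\sqrt\tau$.

By Markov's inequality, there is an event $\Omega_0$ of probability at least $1/2$ on which $\|G-F\|_{C^1}\le C\sqrt\tau$ and, for all $|\theta|\le1$,
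\[
\sup_s|\xi^\theta_s|\le C\sqrt\tau,\qquad \|\omega\xi^\theta\|_2\le C\sqrt{\tau\omega},\qquad \Big|\int_0^\tau U^\theta\cdot dw\Big|\le C\sqrt\omega .
\]

(3) \emph{Averaging over $\theta$.} Take for $r$ a large constant times $\sqrt\tau$, so that $r\ge1/\omega$ and $|G-F|\le r$ on $\Omega_0$. Let $\Theta=\{|\theta|\le C_1r\}$. On $\Omega_0$, Lemma \ref{deform} shows that $G(\Theta)$ contains $S(B-\bar y_\tau)$. Since $G$ has a bounded Lipschitz constant,
\[
\big|\{\theta\in\Theta:\ y^\theta_\tau\in B\}\big|\ge c\,|SB|\ge c\,|B| .
\]
On $\Omega_0$ and for $\theta\in\Theta$ we have $\sup|y^\theta-\bar y|\le C\sqrt\tau$. So $y^\theta$ stays in $Q_3$, and \eqref{energy} gives $\|U^\theta\|_2\le(1+C\sqrt\tau)\sqrt{2\omega}$. As $\sqrt\omega\le C\sqrt\tau\,\omega$, we get $Z^\theta\ge e^{-(1+C\sqrt\tau)\omega}$. Now average \eqref{girs} over $\theta\in\Theta$ and use Fubini's theorem. Constant factors are absorbed in the exponent, because $\sqrt\tau\,\omega\ge1$.
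\end{proof}

\section{General kinetic case}\label{sec-general}

We return to $M$, and assume that the system is kinetic until the proof of Theorem \ref{generic}. Constants may depend on $\delta$, and $t$ is small. The standing assumption implies that $M$ is complete, that the $X_i$ are bounded with all their derivatives, and that the volume of balls grows at most exponentially. In particular
\begin{equation}\label{Elow}
E_t(x,y)\ge c\,d(x,y)^2/t\qquad\text{if }d(x,y)\ge\delta .
\end{equation}

\subsubsection*{Charts and decomposition into sweeps}

For each $x_0\in M$ there is a model \eqref{model} and a submersion $\pi$ from a neighbourhood of $\overline{Q_4}$ to $M$, with $\pi(0)=x_0$, which on $Q_3$ maps the vector fields of the model to $X_0,\dots,X_m$. To see this we distinguish three cases.

Under (F), take foliation coordinates. Under (S) with $X_1(x_0)\ne0$, take coordinates in which $X_1=\partial_v$. The vectors $\partial_v^jb$, $j\ge1$, then span $\R^{n-1}$. So the zeros of $\partial_v(\lambda\cdot b)$ have finite order in $v$ and are isolated.

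Under (S) with $X_1(x_0)=0$, let $\phi_v$ be the flow of $X_1$, let $z\in\R^n$ be coordinates centred at $x_0$, and put
\[
\pi(v,z)=\phi_v(z),\qquad \sigma=1,\qquad\beta=0,\qquad b(v,z)=D\phi_v(z)^{-1}X_0(\phi_vz).
\]
The vectors $\partial_v^jb(0,0)=(\ad X_1)^jX_0(x_0)$, $j\ge1$, span $\R^n$. This persists near the origin, and the critical points are again isolated.

In each case we dilate the coordinates so that $\overline{Q_4}$ lies in the domain. We then extend the coefficients by composing them with a smooth compactly supported map into $Q_4$ which is the identity on $Q_3$. Finitely many of the open sets $\pi(Q_1)$, together with their images under the group, cover $M$. We use only these charts, so all constants are uniform. In particular, for $\bar y\in Q_2$ and small $r$, every point within $cr$ of $\pi(\bar y)$ has a preimage within $r$ of $\bar y$. Since the fibres of $\pi$ have dimension at most one, we also have
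\begin{equation}\label{fibre}
|\pi^{-1}(B)\cap B(\bar y,r)|\ge c\,r\,\mu(B)\qquad\text{for Borel sets } B\subset B(\pi(\bar y),cr).
\end{equation}

\begin{lemma}\label{cut}
There are $\rho,t_0>0$ such that every trajectory $\gamma$ of duration $t\le t_0$ with $d(\gamma_0,\gamma_t)\ge\delta$ can be cut into finitely many consecutive pieces, each of which is the image under a chart of a sweep with the same control.
\end{lemma}

\begin{proof}
Define the size of a time interval $I$ to be the diameter of $\gamma(I)$ under (F), and the oscillation of $s\mapsto\int_0^su$ on $I$ under (S). Let $\rho_0$ be small and let $I$ have size at most $2\rho_0$. Lift the initial point of $\gamma|_I$ to $Q_1$ and solve the model equation with the same control.

Under (F) the chart is a diffeomorphism onto its image, and under (S) the coefficient $\sigma$ is a nonzero constant. In both cases $z$ moves by $O(t)$, the lift stays in $Q_2$, and the diameter of its $v$-component is comparable to the size of $I$, up to an error $O(t)$.

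In particular $[0,t]$ has size at least $\rho_0$, since otherwise $d(\gamma_0,\gamma_t)\le C(\rho_0+t)<\delta$. Cut each time the size reaches $\rho_0$, and attach the incomplete last interval to the one before it. All sizes then lie in $[\rho_0,2\rho_0]$, and we can take $\rho=c\rho_0$.
\end{proof}

\begin{proposition}\label{stable}
There are $t_0,r_0,C>0$ with the following property. Let $t\le t_0$, $d(x,y)\ge\delta$ and $E=E_t(x,y)<\infty$. If $d(x,x')$ and $d(y,y')$ are at most $r/E$, with $r\le r_0$, then $E_t(x',y')\le(1+Cr)E$.
\end{proposition}

\begin{proof}
Cut an almost optimal trajectory into sweeps. Each has energy at most $2E$. By Lemma \ref{move} we can move the beginning of the first to $x'$ and the end of the last to $y'$, keeping the intermediate points fixed.
\end{proof}

\subsubsection*{The lower bound}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Take any trajectory $\gamma$ from $x$ to $y$ of duration $t$. Cut it at times $0=s_0<\dots<s_J=t$ into sweeps of durations $\tau_j$ and energies $\omega_j$. By \eqref{basic},
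\begin{equation}\label{log}
1+\log\omega_j\le2\sqrt{\omega_j}\le C\sqrt t\,\omega_j .
\end{equation}
Until it leaves $Q_3$, the model diffusion projects to a solution of \eqref{sde}. So Proposition \ref{local}, \eqref{fibre}, \eqref{log} and the continuity of the kernel give
\[
p_{\tau_j}(x',x'')\ge e^{-(1+C\sqrt t)\omega_j}\qquad\text{if }\ d(x',\gamma_{s_{j-1}}),\ d(x'',\gamma_{s_j})<c\,\omega_j^{-2}.
\]
In the Chapman--Kolmogorov formula, restrict the $j$-th intermediate point to the ball of radius $c(\omega_j\omega_{j+1})^{-2}$ about $\gamma_{s_j}$. By \eqref{log}, the product of the volumes of these balls is at least $\exp(-C\sqrt t\sum\omega_j)$. Therefore $p_t(x,y)\ge\exp(-(1+C\sqrt t)\sum\omega_j)$. The sum is the energy of $\gamma$, which was arbitrary.
\end{proof}

\subsubsection*{The upper bound}

We use the weighted $L^2$ method of Gaffney and Davies \cite{Gaf,Dav}, with a weight that takes the drift into account. For elliptic operators with drift, compare \cite{NS}. Let $P_t$ be the semigroup of \eqref{sde}.

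\begin{lemma}\label{davies}
Let $B,B'$ be compact, let $t\le1/2$, and let $g$ be smooth with support in $B'$. Then
\[
\|P_tg\|_{L^2(B)}\le Ce^{-(1-t)E_t(B,B')}\|g\|_{L^2},
\]
where $C$ depends only on a bound for the divergences of the $X_i$.
\end{lemma}

\begin{proof}
Multiply the fields by cutoffs which equal $1$ on larger and larger balls and have gradient at most $1$. The divergences stay bounded, the semigroups converge, and the energy needed to leave the ball from $B$ tends to infinity. So we may assume that the fields have compact support.

A \emph{chain} in $\R\times M$ is a finite succession of arcs $s\mapsto(s,\gamma_s)$ of trajectories and of jumps. Fix $j\ge1$. Let an arc cost its energy, and let a jump cost $j$ times its length. Let $\psi=\psi_j$ be the infimal cost of a chain from a given point to $\{t\}\times B'$. This function is $j$-Lipschitz and vanishes on $\{t\}\times B'$. Testing with constant controls, we find at every point of differentiability
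\begin{equation}\label{hj}
\partial_s\psi+X_0\psi\ge\tfrac12\sum_{i\ge1}(X_i\psi)^2 .
\end{equation}

Moreover $\lim_j\min_B\psi_j(0,\cdot)\ge E_t(B,B')$. Indeed, along a sequence of chains of bounded cost issued from $\{0\}\times B$, the total length of the jumps is $O(1/j)$ and the total duration of the arcs tends to $t$. A subsequence of the concatenated controls converges weakly in $L^2$. The paths then converge uniformly to a trajectory from $B$ to $B'$, and the energy is lower semicontinuous.

Let $f=P_{t-s}g$, $\Psi=(1-t)\psi$ and $I(s)=\int e^{2\Psi}f^2d\mu$. Integrating by parts and completing the squares in $X_if$, we obtain
\[
I'(s)\ge\int e^{2\Psi}f^2\Big(2\partial_s\Psi+2X_0\Psi+\dv X_0-\sum_{i\ge1}\big(X_i\Psi+\tfrac12\dv X_i\big)^2\Big)d\mu .
\]
By convexity, $(X_i\Psi+\frac12\dv X_i)^2\le(1-t)(X_i\psi)^2+(\dv X_i)^2/4t$. With \eqref{hj} this gives $I'\ge-CI/t$. Hence $I(0)\le CI(t)=C\|g\|_{L^2}^2$. Let $j\to\infty$.
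\end{proof}

To pass to pointwise bounds we need two rough estimates. For $\tau,\varrho\le1$ and some $N$,
\begin{equation}\label{ks}
\p_x\big(d(x,x_\tau)>\varrho\big)\le Ce^{-c\varrho^2/\tau},\qquad
p_\tau(x,y)\le C\tau^{-N}e^{-c\min(d(x,y),1)^2/\tau}.
\end{equation}
The first follows from the exponential martingale inequality. The second is the bound of Kusuoka and Stroock \cite[Section 3]{KS} for fields on $\R^n$ which are bounded with all derivatives and satisfy the weak H\"ormander condition uniformly. It transfers to $M$ by the usual localization: extend the fields from a coordinate ball about $y$, adding an elliptic noise outside the ball, and decompose the path according to its successive visits to a smaller ball.

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Let $A=E_t(x,y)$ if this is finite, and let $A\ge1/t$ be arbitrary otherwise. By \eqref{Elow}, $A\ge c/t$. Put $\tau=A^{-8}$ and $\varrho=A^{-3}$. Let $B$ and $B'$ be the closed balls of radius $2\varrho$ about $x$ and $y$. We claim that
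\begin{equation}\label{claim}
E_{t-2\tau}(B,B')\ge A-1 .
\end{equation}
Suppose that $E_{t-2\tau}(x',y')<A-1$ for some $x'\in B$ and $y'\in B'$. Apply Proposition \ref{stable}, with $\delta/2$ in place of $\delta$ and $r=CA^{-2}$. Writing $e^X$ for the time one map of a field $X$, we get
\[
E_{t-2\tau}\big(e^{\tau X_0}x,\ e^{-\tau X_0}y\big)\le A-1+C/A<A .
\]
Adding an arc with zero control at each end gives $E_t(x,y)<A$, which is false. This proves \eqref{claim}.

Now write
\[
p_t(x,y)=\iint p_\tau(x,x')\,p_{t-2\tau}(x',y')\,p_\tau(y',y)\,d\mu(x')\,d\mu(y').
\]
By \eqref{ks}, the region where $d(x,x')>\varrho$ or $d(y',y)>\varrho$ contributes at most $C\tau^{-N}e^{-cA^2}$. Choose a smooth $0\le g\le1$ with support in $B'$, equal to $1$ on $B(y,\varrho)$. The remaining region contributes at most $C\tau^{-2N}\int_BP_{t-2\tau}g\,d\mu$. By Lemma \ref{davies} and \eqref{claim},
\[
p_t(x,y)\le CA^{16N}e^{-(1-t)A}\le e^{-(1-C\sqrt t)A},
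\]
since $1+\log A\le2\sqrt A\le C\sqrt t\,A$. If $E_t(x,y)=\infty$, let $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sets}]
Let $E=E_t(x,B)$. If $E=\infty$, the probability is zero by Theorem \ref{main}. Otherwise the theorem and \eqref{Elow} give
\[
\p_x(x_t\in B)\le e^{-(1-(C+1)\sqrt t)E}\int_Me^{-c\,d(x,y)^2/\sqrt t}\,d\mu(y),
\]
and the integral is bounded. Next choose $y\in B$ with $E_t(x,y)\le E+1$. By Proposition \ref{stable}, $E_t(x,\cdot)\le E+C$ on $B(y,E^{-2})$. Hence $\p_x(x_t\in B)\ge E^{-2N}e^{-(1+C\sqrt t)(E+C)}$. Since $E\ge c/t$, the result follows.
\end{proof}

\subsubsection*{Genericity}

The key fact is that functions with a non-isolated critical point have infinite codimension. This goes back to Tougeron \cite{Tou}, and we include a short proof of the form that we need.

\begin{lemma}\label{jets}
Let $k,D\ge1$ and $N=D^k$. In the space of real polynomials of degree at most $N+1$ on $\R^k$ there is an algebraic set $\Sigma$ of codimension at least $D$ with the following property. If the Taylor polynomial of a smooth function $f$ at $0$ is not in $\Sigma$, then $|\nabla f(v)|\ge c|v|^N$ near $0$, for some $c>0$.
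\end{lemma}

\begin{proof}
Write $\mathfrak m$ for the maximal ideal at $0$ and $(\partial f)$ for the ideal generated by the partial derivatives of $f$. Let $\Sigma_{\mathbb C}$ be the set of complex polynomials $f$ of degree at most $N+1$ for which $(\partial f)+\mathfrak m^{N+1}$ has codimension greater than $N$. This is a rank condition on a matrix linear in $f$, so $\Sigma_{\mathbb C}$ is an algebraic cone.

Consider the $D$-dimensional space spanned by the polynomials $\sum_iv_i^j$, $2\le j\le D+1$. For a nonzero element of lowest degree $j$, each $\partial_if$ is $v_i^{j-1}$ times a unit. The codimension above is then at most $(j-1)^k\le N$. So this space meets $\Sigma_{\mathbb C}$ only at $0$, and $\Sigma_{\mathbb C}$ has codimension at least $D$. The same is true of its set $\Sigma$ of real points.

Suppose that the Taylor polynomial of $f$ is not in $\Sigma$. In the ring of smooth germs, the decreasing ideals $(\partial f)+\mathfrak m^j$, $0\le j\le N+1$, cannot all be distinct. By Nakayama's lemma $\mathfrak m^N\subset(\partial f)$, which gives the inequality.
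\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
(2) Take $D=2n$ in Lemma \ref{jets}. Let $\Sigma'$ be the set of $\R^q$-valued polynomials $P$ such that $\lambda\cdot P\in\Sigma$ for some unit $\lambda$. It is closed and semialgebraic, of codimension at least $D-q+1>n$.

Consider a compact subset of a foliation chart, and the condition that at each of its points the Taylor polynomial of $b$ in $v$ lie outside $\Sigma'$. This condition on $X_0$ is open. It is also dense: by counting dimensions, it holds for $b(v,z)+P(v)$ for almost every polynomial $P$ of degree at most $N+1$, and we can multiply $P$ by a cutoff. Covering $M$ by finitely many such sets, we obtain an open dense set of drifts.

For these drifts the critical points of $\lambda\cdot b$ are isolated, and $\partial_v(\lambda\cdot b)$ never vanishes to infinite order in $v$. The $z$-component of $[X_{i_1},[\dots,[X_{i_j},X_0]]]$ is $X_{i_1}\cdots X_{i_j}b$, for indices $i_l\ge1$. So these brackets and $X_1,\dots,X_m$ span the tangent space. This gives (F), and also (S) when $m=1$.

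(1) Condition (S) is open by compactness. After a small perturbation, $X_1$ has finitely many zeros, and at each of them its linear part $A$ is invertible with distinct eigenvalues. After a small perturbation of $X_0$, its value at each zero is a cyclic vector for $A$. At such a zero $(\ad X_1)^jX_0=(-A)^jX_0$, and these vectors, $1\le j\le n$, form a basis. So (S) holds on a fixed neighbourhood of the zeros for all nearby drifts. On the compact complement, the argument of (2) applies.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{Volume preserving noise and entropy}

In this subsection the hypotheses are those of Theorem \ref{entropy}. We write $\phi_s$ for the flow of $X_1$, and $L=\log(1/t)$. By ergodicity, $X_1(x)\neq0$ and $\phi_1x\ne x$ for almost every $x$. By recurrence, the Lyapunov exponent of the direction $X_1$ is zero.

We use the multiplicative ergodic theorem in its tempered form \cite{BP}. For each $\eta>0$ there is a measurable function $\cK\ge1$, finite on an invariant set of full measure, such that
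\begin{equation}\label{temper}
\cK(\phi_sx)\le e^{\eta|s|}\cK(x),\qquad \|D\phi_s(x)\|\le\cK(x)e^{(\chi^*+\eta)|s|}\qquad(s\in\R).
\end{equation}
If $\chi_*>0$, there are also measurable complementary projections $\Pi^-$, $\Pi^+$ and $\Pi^0=\vartheta(\cdot)X_1$, commuting with $D\phi_s$, such that $|\vartheta|\le\cK$ and
\begin{equation}\label{hyp}
\|D\phi_s\Pi^-\|+\|D\phi_{-s}\Pi^+\|\le\cK e^{-(\chi_*-\eta)s}\qquad(s\ge0).
\end{equation}

\subsubsection{A lower bound for the energy}

\begin{proposition}\label{Ebelow}
For almost every $(x,y)$ we have $\liminf_{t\to0}tE_t(x,y)/L^2\ge2/(\chi^*)^2$.
\end{proposition}

\begin{proof}
Fix $0<D<1/\chi^*$, and $\eta$ with $(\chi^*+3\eta)D<1$. Put $\chi=\chi^*+\eta$, and let $\cK(x)<\infty$. Consider a trajectory from $x$ of duration at most $t$, with $\int|u|\le DL$. Cut it at times $s_j$ into $J\le DL+1$ pieces on which $\int|u|\le1$. Let $x_j=\phi_{h_j}x$, where $h_j=\int_0^{s_j}u$, and write $\gamma_{s_j}=\exp_{x_j}\xi_j$. As long as $\xi_j$ is small,
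\[
\xi_{j+1}=D\phi_{h_{j+1}-h_j}\,\xi_j+O(t+|\xi_j|^2),\qquad\xi_0=0 .
\]
With $A=C\cK(x)e^{\eta DL}$, \eqref{temper} gives
\[
|\xi_j|\le A\sum_{i<j}e^{\chi(j-i)}\big(t+|\xi_i|^2\big).
\]
For small $t$ we have $4A^2J^2te^{\chi J}\le1$, and induction yields $|\xi_j|\le2AJte^{\chi j}$. So the trajectory ends within $t^\kappa$ of $\phi_{[-DL,DL]}x$, for some $\kappa>0$ independent of $x$. The same holds for a trajectory run backwards from $y$.

Suppose that a trajectory from $x$ to $y$ of duration $t$ has $\int|u|\le2DL$. Cut it where half of this integral is used. We find $|s|,|s'|\le DL$ with $d(\phi_sx,\phi_{s'}y)\le2t^\kappa$.

Consider the set of pairs $(x,y)$ for which such $s,s'$ exist for some $L\in[N,N+1]$. Discretize $s,s'$ with mesh $e^{-\kappa N}$ and use the invariance of $\mu$. The set has measure at most $C(Ne^{\kappa N})^2e^{-n\kappa N}$, which is summable in $N$ because $n\ge3$. By the Borel--Cantelli lemma, for almost every $(x,y)$ and all small $t$, every trajectory from $x$ to $y$ has $\int|u|>2DL$. Its energy is then at least $2D^2L^2/t$. Let $D$ increase to $1/\chi^*$.
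\end{proof}

\subsubsection{An upper bound for the energy}

Assume $\chi_*>0$ and fix $D>1/\chi_*$. Take $\eta$ so small that $\chi'=\chi_*-2\eta$ satisfies $\chi'D>1$ and $\chi'\ge\eta$, and that $2\eta(D+\eta)<1$. Put $t'=t/\sqrt L$. The next lemma is a version of Katok's shadowing lemma \cite{Kat} in which the flow is perturbed by the drift.

\begin{lemma}\label{shadow}
Let $\mu(\cK\le K_0)>0$. There is a set $\Lambda\subset\{\cK\le K_0\}$ of positive measure such that the following holds, uniformly as $t\to0$. Suppose that $\cK(p),\cK(p')\le K_0$, and that $\phi_Tp\in\Lambda$ and $\phi_{-T'}p'\in\Lambda$ for some $T,T'\in[DL,(D+\eta)L]$. Then there is a trajectory of duration $t-2t'$ and energy at most $(2(D+\eta)^2+o(1))L^2/t$, which starts within $o(t')$ of $p$ and ends within $o(t')$ of $p'$.
\end{lemma}

\begin{proof}
Constants may depend on $K_0$ and $\eta$, but not on two small numbers $r,\varsigma$ to be fixed below. Choose $\Lambda\subset\{\cK\le K_0\}$ of positive measure inside a coordinate chart, so that the point and the three projections vary by at most $\varsigma$ on $\Lambda$.

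Let $J=\lceil T\rceil$ and $J'=\lceil T'\rceil$. Put $a_j=T/J$ for $j<0$ and $a_j=T'/J'$ for $j\ge0$, and define
\[
x_j=\phi_{(j+J)a_j}\,p\quad(-J\le j<0),\qquad x_j=\phi_{(j-J')a_j}\,p'\quad(0\le j\le J').
\]
This is an orbit from $p$ to $p'$ with a single jump, from $\phi_Tp$ to $x_0$, inside $\Lambda$.

Let $\ep=(t-2t')/(J+J')$. On the $j$-th of $J+J'$ intervals of length $\ep$ we use the constant control $(a_j+\theta_j)/\ep$. We ask that the trajectory pass through points $\exp_{x_j}\xi_j$, that is,
\[
\exp_{x_{j+1}}\xi_{j+1}=e^{(a_j+\theta_j)X_1+\ep X_0}\big(\exp_{x_j}\xi_j\big),\qquad -J\le j<J'.
\]
Let $A_j=D\phi_{a_j}(x_j)$ for $j\ne-1$. Let $A_{-1}=\iota\,D\phi_{a_{-1}}(x_{-1})$, where
\[
\iota=\sum_{\bullet\in\{-,0,+\}}\Pi^\bullet(x_0)\Pi^\bullet(\phi_Tp)=I+O(\varsigma).
\]
All the $A_j$ are invertible and commute with the projections. The equations become
\begin{equation}\label{rec}
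\xi_{j+1}=A_j\xi_j+\theta_jX_1(x_{j+1})+N_j(\xi_j,\theta_j),
\end{equation}
where
\[
|N_j(0,0)|\le C(\ep+\varsigma\mathbf 1_{j=-1}),\qquad
\|DN_j(\xi,\theta)\|\le C(\ep+|\xi|+|\theta|+\varsigma\mathbf 1_{j=-1}).
\]

Write $A_{j,i}$ for the product of the $A$'s, or of their inverses, which leads from $x_i$ to $x_j$. Equation \eqref{rec} holds at any fixed point of
\begin{equation}\label{fix}
\theta_j=-\vartheta(N_j),\qquad
\xi_j=\sum_{i<j}A_{j,i+1}\Pi^-N_i-\sum_{i\ge j}A_{j,i+1}\Pi^+N_i .
\end{equation}
Put $k_i=\exp(\eta\min(|i|,\,i+J,\,J'-i))$. By \eqref{temper}, $\cK(x_i)\le K_0k_i$. By \eqref{hyp}, applied on each side of the jump, the coefficient of $N_i$ in \eqref{fix} has norm at most $Ck_ie^{-(\chi_*-\eta)|i-j|}$.

We use the norm $\max_j(|\xi_j|+|\theta_j|)/W_j$, where $\theta_{J'}=0$ and
\[
W_j=re^{-\chi'|j|}+\ep L^{1/4}k_j .
\]
Since $W_i\le e^{\chi'|i-j|}W_j$, the right side of \eqref{fix} has norm at most $C\max_ik_i|N_i|/W_i$. At the origin this is at most $C(L^{-1/4}+\varsigma/r)$. On the unit ball, the Lipschitz constant of the right side is at most
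\[
C\max_ik_i\big(\ep+W_i+\varsigma\mathbf 1_{i=-1}\big)\le C(r+\varsigma)+o(1),
\]
because $k_i\le e^{\chi'|i|}$ and $k_i^2\le Ct^{-2\eta(D+\eta)}$. Fix $r$ small and then $\varsigma$ much smaller. For small $t$ we have a contraction of the unit ball, and hence a fixed point.

At the two ends, $W_j\le rt^{\chi'D}+CtL^{-3/4}=o(t')$. Also $\sum|\theta_j|\le\sum W_j=O(1)$ and $a_j\le1$. The energy is therefore at most $(J+J'+O(1))/2\ep$, which is the required bound.
\end{proof}

\begin{proposition}\label{Eabove}
For almost every $(x,y)$ we have $\limsup_{t\to0}tE_t(x,y)/L^2\le2/\chi_*^2$.
\end{proposition}

\begin{proof}
For each large integer $K_0$ fix a set $\Lambda$ as in Lemma \ref{shadow}. Given an integer $L_0$, let $\mathcal G$ be the set of $p$ with $\cK(p)\le K_0$ such that, for every $L\ge L_0$, both the forward and the backward orbit of $p$ visit $\Lambda$ at a time in $[DL,(D+\eta)L]$. By Birkhoff's theorem, $\mathcal G$ increases with $L_0$ to almost all of $\{\cK\le K_0\}$. So for almost every $(x,y)$ there are $K_0,L_0$ such that $\phi_1x$ and $\phi_{-1}y$ are Lebesgue density points of $\mathcal G$. We may also assume $\phi_1x\ne x$ and $\phi_{-1}y\ne y$.

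The point $x^t=e^{X_1+t'X_0}x$ is within $Ct'$ of $\phi_1x$, and $E_{t'}(x,x^t)\le1/2t'$. By Proposition \ref{stable}, $E_{t'}(x,\cdot)\le C/t'$ on $B(x^t,ct')$. By the density property, $B(x^t,ct'/2)$ contains a point $p\in\mathcal G$ when $t$ is small. In the same way, with $y^t=e^{-X_1-t'X_0}y$, we have $E_{t'}(\cdot,y)\le C/t'$ on $B(y^t,ct')$, and $B(y^t,ct'/2)$ contains a point $p'\in\mathcal G$.

Lemma \ref{shadow} joins $B(x^t,ct')$ to $B(y^t,ct')$ in time $t-2t'$. Thus
\[
E_t(x,y)\le\big(2(D+\eta)^2+o(1)\big)L^2/t+C\sqrt L/t .
\]
Let $D\to1/\chi_*$ and $\eta\to0$ along sequences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
For $x\ne y$, Theorem \ref{main} gives $\log p_t(x,y)=-(1+o(1))E_t(x,y)$. The first statement follows from Propositions \ref{Ebelow} and \ref{Eabove}; the second of these is not needed if $\chi_*=0$. Let $n=3$. Since the volume is preserved, the two transverse exponents are opposite, so $\chi_*=\chi^*$. By Pesin's formula \cite{Pes}, the entropy is the sum of the positive exponents. Hence $h=\chi^*$, which proves \eqref{eq-entropy}.
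\end{proof}

\subsection{Linear flows on the torus}\label{sec-torus}

Let $M=\R^2/\mathbb Z^2$ and $X_1=\partial_1+\alpha\partial_2$, with $\alpha$ irrational and with flow $\phi_s$. Let $X_0$ be any drift satisfying (S), for instance $\sin(2\pi x^1)\partial_2$. Let $q_j$ be the denominators of the convergents of $\alpha$, and put $\nu=\limsup\log q_{j+1}/\log q_j$. This number can take any value in $[1,\infty]$.

\begin{proposition}
For every $x$ and almost every $y$,
\[
\liminf_{t\to0}\frac{\log|\log p_t(x,y)|}{\log(1/t)}=3,\qquad
\limsup_{t\to0}\frac{\log|\log p_t(x,y)|}{\log(1/t)}=1+2\nu .
\]
\end{proposition}

\begin{proof}
By Theorem \ref{main} we may replace $|\log p_t|$ by $E_t$. Since $X_1$ is constant, a trajectory from $x$ of duration $\tau$ ends within $C\tau$ of $\phi_sx$, where $s=\int u$.

(1) \emph{Upper bounds.} Let $\kappa\le1/2$ and $y^t=e^{-X_1-(1-\kappa)tX_0}y$. By Proposition \ref{stable}, $E_{(1-\kappa)t}(\cdot,y)\le C/t$ on $B(y^t,ct)$, with $c$ independent of $\kappa$. The segment $\phi_{[0,q_j]}x$ is $C/q_j$-dense. If $t\ge C'/q_j$, it therefore meets $B(y^t,ct/2)$. For a small fixed $\kappa$, a constant control then leads from $x$ into $B(y^t,ct)$ in time $\kappa t$. So $E_t(x,y)\le Cq_j^2/t$ whenever $t\ge C'/q_j$. Taking $t=C'/q_j$ bounds the lower limit by $3$. Taking for each $t$ the first admissible $j$ bounds the upper limit by $1+2\nu$.

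(2) \emph{Lower bounds.} We have $E_t(x,y)\ge R^2/2t$ unless $y$ lies in the $Ct$-neighbourhood of $\phi_{[-R,R]}x$. For $R=t^{\eta-1}$ this neighbourhood has area $O(t^\eta)$. The Borel--Cantelli lemma over dyadic ranges of $t$ shows that the lower limit is at least $3-2\eta$ for almost every $y$.

Next take $t=q_j^{-1-\eta}$ and $R=q_{j+1}q_j^{-\eta}$. The $j$-th convergent is within $1/(q_jq_{j+1})$ of $\alpha$. So the segment stays within $t$ of a closed curve of length $Cq_j$, and the area is $O(q_j^{-\eta})$, which is summable. Hence the upper limit is at least $1+2(\nu-\eta)/(1+\eta)$ for almost every $y$. Let $\eta\to0$.
\end{proof}

\subsection{A solvable diffusion}

Yor's process is the solution of the It\^o equation $dx^1=\sigma x^1dw$, $dx^2=x^1dt$ on $(0,\infty)\times\R$, with a constant $\sigma>0$. Here $X_1=\sigma x^1\partial_1$ and $X_0=x^1\partial_2-\frac\sigma2X_1$. These fields are invariant under the maps $(x^1,x^2)\mapsto(ax^1,ax^2+a')$, $a>0$, which act transitively by isometries of the hyperbolic metric. Since $[X_1,X_0]=\sigma x^1\partial_2$, condition (S) holds.

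The cost $\Psi_t$ of \cite{PP} is the infimum of $\int|u|^2$ for the drift $x^1\partial_2$. Shifting the control by $\sigma/2$ shows that $\sqrt{\Psi_t}$ and $\sqrt{2E_t}$ are infinite together or differ by at most $\sigma\sqrt t/2$. Theorem \ref{main} therefore gives
\[
\log p_t(x,y)=-\tfrac12\big(1+O(\sqrt t)\big)\Psi_t(x,y),\qquad x\ne y .
\]
This is the Varadhan formula of \cite{PP}, without the numerical step. In the same way, Corollary \ref{sets} applies to the solvable example of \cite{BW}, in which the event is a hyperbolic half-plane.

\subsection{A drift for which the formula fails}\label{sec-bad}

On $(\R/2\pi\mathbb Z)^3$ take $X_1=\partial_1$, $X_2=\partial_2$ and $X_0=(1-\cos x^2)\partial_3$. The noise spans a foliation and the weak H\"ormander condition holds, but $1-\cos x^2$ has a curve of critical points in each leaf. For $x=0$ and $y=(1,0,0)$ we have $E_t(x,y)=1/2t$. On the other hand, the third coordinate of the diffusion lies in $[0,2t]$. By continuity of the density, $p_t(x,y)=0$ for all small $t$. So the condition on critical points cannot be dropped from (F).

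\begin{thebibliography}{99}

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BL} G. Ben Arous and R. L\'eandre, D\'ecroissance exponentielle du noyau de la chaleur sur la diagonale (II), \emph{Probab. Theory Related Fields} 90 (1991).

\bibitem{BW} G. Ben Arous and J. Wang, Very rare events for diffusion processes in short time, arXiv preprint, January 2019.

\bibitem{Bis} J.-M. Bismut, \emph{Large Deviations and the Malliavin Calculus}, Birkh\"auser, 1984.

\bibitem{CPR} G. Cibelli, S. Polidoro and F. Rossi, Sharp estimates for Geman--Yor processes and applications to arithmetic average Asian options, \emph{J. Math. Pures Appl.} 129 (2019).

\bibitem{Dav} E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, \emph{Amer. J. Math.} 109 (1987).

\bibitem{DM} F. Delarue and S. Menozzi, Density estimates for a random noise propagating through a chain of differential equations, \emph{J. Funct. Anal.} 259 (2010).

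\bibitem{Fra} J. Franchi, Exact small time equivalent for the density of the circular Langevin diffusion, arXiv:1510.04070.

\bibitem{Gaf} M. P. Gaffney, The conservation property of the heat equation on Riemannian manifolds, \emph{Comm. Pure Appl. Math.} 12 (1959).

\bibitem{Kat} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).

\bibitem{Kol} V. N. Kolokoltsov, \emph{Semiclassical Analysis for Diffusions and Stochastic Processes}, Lecture Notes in Math. 1724, Springer, 2000.

\bibitem{Kun} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{KS} S. Kusuoka and D. Stroock, Applications of the Malliavin calculus, Part II, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 32 (1985).

\bibitem{Le} R. L\'eandre, Majoration en temps petit de la densit\'e d'une diffusion d\'eg\'en\'er\'ee, \emph{Probab. Theory Related Fields} 74 (1987); Minoration en temps petit de la densit\'e d'une diffusion d\'eg\'en\'er\'ee, \emph{J. Funct. Anal.} 74 (1987).

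\bibitem{Lob} C. Lobry, Une propri\'et\'e g\'en\'erique des couples de champs de vecteurs, \emph{Czechoslovak Math. J.} 22 (1972).

\bibitem{NS} J. R. Norris and D. W. Stroock, Estimates on the fundamental solution to heat flows with uniformly elliptic coefficients, \emph{Proc. London Math. Soc.} 62 (1991).

\bibitem{PP} S. Pagliarani and S. Polidoro, A Yosida's parametrix approach to Varadhan's estimates for a degenerate diffusion under the weak H\"ormander condition, arXiv:2105.03992.

\bibitem{Per} P. Perruchaud, Small time expansion for a strictly hypoelliptic kernel, arXiv:2301.06904.

\bibitem{Pes} Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977).

\bibitem{RYZ} C. Ren, S. Yang and T. Zhang, Small time asymptotics for kinetic SDEs with singular drift, arXiv:2610.21396.

\bibitem{Tou} J.-C. Tougeron, Id\'eaux de fonctions diff\'erentiables I, \emph{Ann. Inst. Fourier} 18 (1968).

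\bibitem{Var} S. R. S. Varadhan, On the behavior of the fundamental solution of the heat equation with variable coefficients, \emph{Comm. Pure Appl. Math.} 20 (1967).

\end{thebibliography}

\end{document}
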